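\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\phi}{\varphi}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}

\title{A short proof of the geometric Frey--Mazur theorem}
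\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bakker and Tsimerman proved that two non-isotrivial elliptic curves over a complex curve $B$ with isomorphic $p$-torsion are isogenous, once $p$ is large in terms of the gonality of $B$. We give a short proof which takes place entirely on $B$. Low gonality produces many short loops, the monodromy along these loops lifts the torsion isomorphism to a small integer matrix, and a subharmonicity argument shows that such a lift must come from an isogeny. The resulting bound on $p$ is polynomial in the gonality.
\end{abstract}
\maketitle

\section{Introduction}

The Frey--Mazur conjecture, which goes back to \cite{mazur}, predicts that two elliptic curves over $\Q$ whose $p$-torsion Galois modules agree for one large prime $p$ are isogenous. Over the function field of a curve in characteristic $0$, the corresponding statement is a theorem of Bakker and Tsimerman \cite{BT16}, and there ``large'' depends only on the gonality of the curve, that is, on the least degree of a map from its compactification to $\P^1$. Our purpose is to give a short proof of their theorem, in the following form.

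\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $U$ be a smooth connected curve of gonality $n$ over an algebraically closed field $k$ of characteristic $0$, let $\E_1,\E_2$ be non-isotrivial elliptic curves over $U$, and let $p>(2n)^C$ be prime. Then every isomorphism of local systems $\phi:\E_1[p]\to\E_2[p]$ is a scalar multiple of one induced by a cyclic isogeny $\E_1\to\E_2$.
\end{theorem}

Spreading out gives the same statement for elliptic curves over the field $k(U)$ and their Galois representations. There is also a geometric form. Let $X(p)$ be the compactified modular curve classifying elliptic curves with a basis of the $p$-torsion up to scalars, and let $Z(p)$ be the quotient of $X(p)\times X(p)$ by the diagonal action of $\PGL_2(\F_p)$. Away from the cusps, a point of $Z(p)$ is a pair of elliptic curves with an isomorphism of their $p$-torsion up to scalars. A \emph{Hecke curve} is the closure of the locus where this isomorphism comes from a cyclic isogeny of a given degree prime to $p$.

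\begin{theorem}\label{geometric}
Let $B$ be a smooth projective connected curve of gonality $n$ over $k$, and let $p>(2n)^C$ be prime. Then every nonconstant map $B\to Z(p)$ factors through a Hecke curve.
\end{theorem}

These statements contain Theorems 1--3 of \cite{BT16}, where no rate of growth in $n$ is given. In particular they recover the conjecture of Kani and Schanz \cite{kani} that for large $p$ all rational and elliptic curves on $Z(p)$ are Hecke curves.

The proof in \cite{BT16}, which extends \cite{BT13}, applies Riemann--Hurwitz to a curve in $(X(p)\times X(p))^n$. Bounding the ramification requires a comparison of the hyperbolic metrics on the open and the compact modular curve, separate repulsion theorems for CM points, cusps and diagonals, and a multiplicity estimate for each. We know of no other proof in this generality. Sajadi \cite{sajadi}, building on Looper and Yap \cite{LY}, has recently treated semistable curves in every characteristic using non-archimedean equidistribution, with a bound depending on the genus of the base.

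Our argument uses neither ramification estimates nor the geometry of $X(p)$. We give $U$ the metric pulled back by the two period maps and proceed in three steps.
\begin{enumerate}
\item A positive proportion of the points of $U$ lie on two loops of length $O(\log 2n)$ whose monodromies do not commute. This is a pigeonhole argument with random paths, and it is the only place where the gonality enters.
\item At such a point the two loops determine $\phi$ up to a scalar. By Cramer's rule, a multiple of $\phi$ lifts to an integer matrix of size $(2n)^{O(1)}$.
\item Unless $\phi$ comes from an isogeny, small lifts exist only on a small proportion of $U$. This follows by integrating the Laplacian of a single function.
\end{enumerate}

Each step has antecedents. That low gonality obstructs expansion is the principle behind \cite{zograf,abramovich,EHK}, and step (1) is related to Korevaar's eigenvalue bounds \cite{korevaar}. In place of eigenvalues we use the balancing argument of Bourguignon, Li and Yau \cite{BLY} and the classical length--area method; Ji, Song and Xie \cite{JSX} have recently applied the latter to lifts of circles in order to bound torsion. Solving linear congruences with small coefficients, as in step (2), is a device from the repulsion arguments of \cite{BT13,BT16}. Step (3) is modelled on the volume estimates in tubes of Hwang and To \cite{HT} and \cite[\S5]{BT16}. No result of these papers is assumed in the proofs of Theorems \ref{main} and \ref{geometric}.

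\subsection{Outline of the paper}
Section \ref{lattices} sets up the metrics. Section \ref{loops} carries out steps (1) and (2), and Section \ref{volume} carries out step (3). The theorems are deduced in Section \ref{proof}.

\subsection{Notation and conventions}
All constants implied by $\ll$, $\gg$ and $O(\cdot)$ are absolute, and $p$ is an odd prime. The upper half-plane has curvature $-1$. The Fubini--Study distance is normalized by $\cos\dist([e],[e'])=|\langle e,e'\rangle|$ for unit vectors $e,e'$, so that a line has area $\pi$. On a Riemann surface we regard the Laplacian as a distribution-valued $2$-form: $\Delta u=(u_{ss}+u_{tt})\,ds\,dt$ in any holomorphic coordinate $s+it$.

\section{Period lattices}\label{lattices}

Until Section \ref{proof} we work over $\C$. Let $\E_1,\E_2$ be non-isotrivial elliptic curves over $U$, let $B$ be the smooth compactification of $U$, and let $j_1,j_2:B\to\P^1$ be the $j$-invariants.

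\subsection{Metrics and heights}
Let $\Lambda_i$ be the local system $H_1(\E_{i,x},\Z)$, so that $\E_i[p]=\Lambda_i/p\Lambda_i$. A local oriented basis identifies $\Lambda_i$ with $\Z\tau_i+\Z$, where $\tau_i$ is a holomorphic function with $y_i:=\im\tau_i>0$. Dividing by $\sqrt{y_i}$ makes each fiber a Euclidean lattice of covolume $1$, independently of the basis. The \emph{height} $h_i(x)$ is the inverse square of the length of a shortest nonzero vector of $\Lambda_{i,x}$. Equivalently, it is the largest value of $y_i(x)$ over all bases. It is attained by a \emph{reduced} basis, one for which $\tau_i(x)$ lies in the standard fundamental domain. Put $h=h_1h_2$.

We give $U$ the metric
\[g=\frac{|d\tau_1|^2}{y_1^2}+\frac{|d\tau_2|^2}{y_2^2},\]
deleting from U the finitely many zeros of $g$ whenever we use it. Lengths, gradients and volumes refer to $g$, and $\omega$ is its area form. Since the modular curve of level one has area $\pi/3$,
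\begin{equation}\label{area}
\vol(U)=\frac{\pi}{3}(\deg j_1+\deg j_2),\qquad \Delta(-\log y_1y_2)=\omega.
\end{equation}
The squared length of a nonzero flat section of $\Lambda_i\otimes\R$ is $1/\im(\gamma\tau_i)$ for some $\gamma\in\SL_2(\R)$, so its logarithm has gradient of norm at most $1$. Hence $\log h_i$ is Lipschitz, and
\begin{equation}\label{transport}
\text{transport in $\Lambda_i\otimes\R$ along a path of length $\ell$ has norm at most $e^{\ell/2}$.}
\end{equation}

\subsection{Lifts}
Let $V=\Hom(\Lambda_1,\Lambda_2)$, with the Hilbert--Schmidt norm $\|\cdot\|$. By \eqref{transport}, a nonzero flat section $v$ satisfies
\begin{equation}\label{gradient}
\bigl|\nabla\log\|v\|^2\bigr|\le2.
\end{equation}
As a real linear map between lattices of covolume $1$ in $\C$, an element $v\in V_x$ has the form $z\mapsto\alpha z+\beta\bar z$, with $\|v\|^2=2|\alpha|^2+2|\beta|^2$ and $\det v=|\alpha|^2-|\beta|^2$. Thus $q(v):=2|\beta|$ is a seminorm which vanishes exactly when $v$ is complex linear. In local bases write $v(\tau_1)=a\tau_2+b$ and $v(1)=c\tau_2+d$. Solving for $\beta$ gives
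\begin{equation}\label{q}
q(v)^2=\|v\|^2-2\det v=\frac{|P_v|^2}{y_1y_2},\qquad P_v:=\tau_1(c\tau_2+d)-(a\tau_2+b).
\end{equation}

\begin{definition*}
Let $\phi:\E_1[p]\to\E_2[p]$ be an isomorphism. A \emph{lift} of $\phi$ at $x$ is an element $v\in V_x$ whose reduction modulo $p$ lies in $\F_p^\times\phi$. We extend it to a flat section near $x$, and call it \emph{Hodge} if the holomorphic function $P_v$ vanishes identically.
\end{definition*}

A lift has nonzero determinant, and it is an integer multiple of a primitive lift.

\begin{lemma}\label{hodge}
If $\phi$ has a Hodge lift at some point, then $\phi$ is a scalar multiple of the map induced by a cyclic isogeny.
\end{lemma}

\begin{proof}
Let $v$ be a primitive Hodge lift. By analytic continuation, $\tau_1=(a\tau_2+b)/(c\tau_2+d)$ on the whole universal cover of $U$, and every monodromy translate $v'$ of $v$ is also Hodge. As $\tau_2$ is nonconstant, $v$ and $v'$ define the same M\"obius transformation, so $v'=\pm v$. Since $\phi$ is invariant we have $v'\equiv v \pmod p$, and so $v'=v$. Thus $v$ is a morphism of variations of Hodge structure over $U$. The functor $H_1$ from abelian schemes over $U$ to such variations is fully faithful \cite[4.4.3]{deligne}, so $v$ is an isogeny. It is cyclic because $v$ is primitive.
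\end{proof}

\section{Short loops}\label{loops}

\subsection{Balanced rational curves}
The next lemma is the balancing argument of \cite{BLY}, applied to a rational normal curve.

\begin{lemma}\label{balanced}
Let $\nu$ be a probability measure on $\P^1$ without atoms, and let $\kappa\ge0$ be an integer. There is a holomorphic map $F:\P^1\to\P^\kappa$ of degree $\kappa$ such that the preimage of every ball of radius $\pi/4$ has measure at most $2/(\kappa+1)$.
\end{lemma}

\begin{proof}
We may assume $\kappa\ge1$. Let $e(t)$ be a unit vector representing $[1:t:\dots:t^\kappa]$, and put $I(A)=\int\log|Ae(t)|\,d\nu$ for $A\in\SL_{\kappa+1}(\C)$. Suppose that the operator norms $\|A_i\|$ tend to infinity and that $A_i/\|A_i\|$ converges. The limit is nonzero, so it kills $e(t)$ for only finitely many $t$. Therefore $\log|A_ie(t)|/\log\|A_i\|$, which lies in $[-\kappa,1]$, tends to $1$ almost everywhere, and $I(A_i)\to\infty$. It follows that $I$ attains its minimum at some $A$. Set $F(t)=[Ae(t)]$.

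Given $\xi\in\P^\kappa$, let $\Pi$ be the orthogonal projection onto the line $\xi$. The derivative of $I\bigl(\exp(s(\Pi-\frac1{\kappa+1}))A\bigr)$ vanishes at $s=0$, which says that
\[\int\cos^2\dist(F(t),\xi)\,d\nu=\frac1{\kappa+1}.\]
The integrand is at least $1/2$ when $\dist(F(t),\xi)\le\pi/4$.
\end{proof}

\subsection{Random paths}
For the rest of this section we assume that $\E_1[2]$ is constant, that $\deg j_2\le\deg j_1$, and that $f:B\to\P^1$ is a map of degree $n$.

The Legendre parameter of $\E_1$ is a map $\lambda:U\to\C\smallsetminus\{0,1\}$. If $m$ is its degree, then $\deg j_1=6m$, and so $\vol(U)\le4\pi m$ by \eqref{area}. Up to sign, the monodromy of $\Lambda_1$ is $\lambda_*$ followed by the classical isomorphism of the free group $\pi_1(\C\smallsetminus\{0,1\})$ with $\Gamma(2)/\{\pm1\}$.

\begin{prop}\label{short}
There is a measurable set $G\subset U$ with $\vol(G)\gg\vol(U)$ such that each $x\in G$ is the base point of two loops of length $O(\log2n)$ whose monodromies $A_1,A_1'$ on $\Lambda_1$ satisfy $A_1A_1'\ne\pm A_1'A_1$.
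\end{prop}

\begin{proof}
Choose a positive integer $R=O(\log 2n)$ so that
\begin{equation}\label{choice}
2^{R-1}>2K(4R+1),\qquad\text{where }K:=2^{20}nR^2.
\end{equation}
Let $D$ be the disk $|z-\frac12|<\frac14$. Let $\mu$ be the probability measure on $\lambda^{-1}(D)$ obtained by choosing $z\in D$ uniformly and then choosing uniformly one of its $m$ preimages. Apply Lemma \ref{balanced} to $f_*\mu$ with $\kappa=\lfloor m/K\rfloor$. This gives a map $\Psi=F\circ f:B\to\P^\kappa$ such that
\begin{equation}\label{spread}
\mu\{y:\dist(\Psi(y),\xi)\le\pi/4\}<2K/m\qquad\text{for all }\xi\in\P^\kappa,
\end{equation}
and the pullback of the Fubini--Study metric by $\Psi$ has area $\pi n\kappa\le\pi nm/K$.

The circles of radius $\frac12$ about $0$ and $1$, based at $\frac12$, freely generate $\pi_1(\C\smallsetminus\{0,1\})$. For each of the $2^R$ positive words $w$ of length $R$ in these generators, let $\eta_w:[0,1]\to\C$ be the corresponding loop, run at constant speed $\pi R$. Choose $w$ and two points $z,z'\in D$ uniformly and independently, and put
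\[\eta(t)=\eta_w(t)-\tfrac12+(1-t)z+tz'.\]
This path runs from $z$ to $z'$ at speed at most $4R$. It stays within $\frac14$ of $\eta_w(t)$, so it represents $w$ in $\pi_1(\C\smallsetminus\{0,1\},D)$. For fixed $w$ and $z'-z$, the $z$ for which $\eta$ meets a given point lie on a curve. So $\eta$ almost surely avoids $\lambda(B\smallsetminus U)$ and the critical values of $\lambda$, and then it has $m$ lifts to $U$. Let $\gamma$ be one of them, chosen uniformly. Its starting point $x$ has law $\mu$ and is independent of $(w,z')$, and $\gamma$ is determined by $(x,w,z')$.

We estimate the length of $\gamma$ in an arbitrary conformal metric $\rho\,|d\lambda|$ on $U$, possibly with zeros, of area $\mathcal A$. Fix $t$. Given $w$ and whichever of $z,z'$ has the smaller coefficient, $\eta(t)$ is uniform on a disk of radius at least $\frac18$. Its law therefore has density at most $64/\pi$. Given $\eta$, the point $\gamma(t)$ is uniform in the fiber over $\eta(t)$. Hence the mean of $\rho(\gamma(t))^2$ is at most $64\mathcal A/\pi m$, and by Cauchy--Schwarz the mean length of $\gamma$ is at most
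\[32R\sqrt{\mathcal A/\pi m}.\]
This is at most $64R$ for the metric $g$, and at most $1/32$ for the metric pulled back by $\Psi$. Call $\gamma$ \emph{short} if its length is at most $512R$ and the length of $\Psi\circ\gamma$ is at most $\pi/4$. By Markov's inequality, $\gamma$ is short with probability at least $3/4$.

Let $G$ be the set of $x$ for which $\gamma$ is short with conditional probability at least $1/2$. Then $\mu(G)\ge1/2$. On $\lambda^{-1}(D)$ we have $g\ge|d\tau_1|^2/y_1^2\gg|d\lambda|^2$, so $\vol(G)\gg m\gg\vol(U)$.

Now fix $x\in G$ and average over $z'\in D$. The mean number of words giving a short path is at least $2^{R-1}$. Every short path ends at a point $y\in\lambda^{-1}(z')$ with $\dist(\Psi(y),\Psi(x))\le\pi/4$, and by \eqref{spread} the mean number of such points is less than $2K$. By \eqref{choice}, for some $z'$ there are more than $4R+1$ words giving short paths with the same endpoint. Let $w_0$ be one of these words. Going out along any of the paths and back along that of $w_0$, we obtain loops at $x$ of length at most $1024R$. Their images under $\lambda$ are more than $4R+1$ distinct elements $ww_0^{-1}$ of the free group, each of word length at most $2R$.

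These elements cannot all commute. If they did, they would be powers of a single nontrivial element, whose $i$th power has word length at least $|i|$, and there would be at most $4R+1$ of them.
\end{proof}

\subsection{Small lifts}

\begin{cor}\label{small}
There is an absolute constant $C_0$ such that, if $p>T:=(2n)^{C_0}$, the following hold for every $x\in G$.
\begin{enumerate}
\item[(a)] The images of $A_1$ and $A_1'$ in $\PGL_2(\F_p)$ do not commute.
\item[(b)] If $\phi:\E_1[p]\to\E_2[p]$ is an isomorphism, then $h(x)<T$, and $\phi$ has a lift $v$ at $x$ with $\|v\|^2<T$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $A_i,A_i'$ be the monodromies of the two loops on $\Lambda_i$. By \eqref{transport} their operator norms are at most some $M=(2n)^{O(1)}$.

We claim that if $A_i$ and $A_i'$ do not commute, then $h_i(x)\le M$. Otherwise a shortest vector $e\in\Lambda_{i,x}$ has $|e\wedge A_ie|\le M/h_i(x)<1$. This quantity is an integer, so $A_ie=\pm e$, and likewise $A_i'e=\pm e$. But two elements of $\SL_2(\Z)$ which fix $e$ up to sign commute. This proves the claim. When $h_i(x)\le M$, the length of a vector is within a factor $O(M^{1/2})$ of the Euclidean norm of its coordinates in a reduced basis. In such a basis $A_i$ and $A_i'$ thus have entries $O(M^2)$.

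This applies to $i=1$. The nonzero matrices $A_1A_1'\mp A_1'A_1$ have entries $O(M^4)$, so they remain nonzero modulo $p$ if $C_0$ is large. As $A_1A_1'$ and $A_1'A_1$ have the same determinant, (a) follows.

For (b), the pairs $(A_1,A_1')$ and $(A_2,A_2')$ are conjugate by $\phi$ modulo $p$, so the claim applies to $i=2$ too. In particular $h(x)\le M^2$. In reduced bases, consider the linear equations
\[XA_1=A_2X,\qquad XA_1'=A_2'X\]
in the four entries of $X$. Their coefficients are integers of size $O(M^2)$. If $X$ is a solution modulo $p$, then $\phi^{-1}X$ commutes with $A_1$ and $A_1'$. A nonscalar $2\times2$ matrix has commutative centralizer, so $\phi^{-1}X$ is scalar by (a). The system therefore has rank $3$ modulo $p$, with solution space $\F_p\phi$. Choose three equations which are independent modulo $p$. Their signed $3\times3$ minors form a lift $v$ of $\phi$ with entries $O(M^6)$, and so $\|v\|=O(M^7)$.
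\end{proof}

\section{Volume estimates}\label{volume}

We now show that small lifts are rare. The assumptions of Section \ref{loops} are not needed here.

\begin{prop}\label{rare}
Let $T,L\ge1$, put $S=2Te^L$, and suppose $p>6S^5$. Let $\phi:\E_1[p]\to\E_2[p]$ be an isomorphism with no Hodge lift. Let $G_T$ be the set of $x\in U$ such that $h(x)<T$ and $\phi$ has a lift $v$ at $x$ with $\|v\|^2<T$. Then
\[\vol(G_T)\ll\vol(U)/L.\]
\end{prop}

The idea is that $\log q(v)^2$ has Laplacian at least $\omega$ by \eqref{area} and \eqref{q}, while a Laplacian on $B$ has total mass zero. To get a function on $B$ we must cut off where $q(v)$ is large. Near the cusps many lifts can have small $q(v)$ at once, so we first modify $q$ there. Put $H=S^7$ and
\[Q(v)=q(v)^2\max(1,h/H),\qquad\sigma_v=\log Q(v).\]
Call a lift $v$ \emph{admissible} if it is primitive, $|\det v|\le T$ and $Q(v)\le S$. By \eqref{q}, an admissible lift has $\|v\|^2\le2S$.

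\subsection{Uniqueness of admissible lifts}

\begin{lemma}\label{unique}
At each point of $U$ there is at most one admissible lift, up to sign.
\end{lemma}

\begin{proof}
Let $v,v'$ be admissible. The integral bilinear form $(v,v')=\det(v+v')-\det v-\det v'$ satisfies $|(v,v')|\le\|v\|\|v'\|\le2S$, and likewise $0<|(v,v)|\le2S$. Since $v'$ is a multiple of $v$ modulo $p$, the vector
\[v''=\frac{(v,v)v'-(v,v')v}{p}\]
is integral. The triangle inequality for $\|\cdot\|$ and $Q^{1/2}$ gives $\|v''\|^2\le32S^3/p^2<1$ and $Q(v'')\le16S^3/p^2<1/H$. The first bound forces $\det v''=0$. If $v''\neq0$, then $v''(e)=(e_1\wedge e)\,e_2$ for some nonzero $e_i\in\Lambda_{i,x}$. In that case $q(v'')^2=|e_1|^2|e_2|^2\ge1/h$, so $Q(v'')\ge1/H$, a contradiction. Hence $v''=0$, and $v'=\pm v$ by primitivity.
\end{proof}

\subsection{An energy bound}
Let $W\subset U$ be the set of points at which there is an admissible lift $v$ with $Q(v)\ge2T$. By Lemma \ref{unique}, the function $|\nabla\sigma|:=|\nabla\sigma_v|$ is well defined almost everywhere on $W$. The point of the next lemma is that the constant does not depend on $T$ or $L$.

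\begin{lemma}\label{energy}
$\int_W|\nabla\sigma|^2\,\omega\ll\vol(U)$.
\end{lemma}

\begin{proof}
On $W\cap\{h\le H\}$ we have $Q(v)=\|v\|^2-2\det v\ge2|\det v|$, so that $\|v\|^2\le2Q(v)$. By \eqref{gradient}, $|\nabla\sigma|\le4$ almost everywhere on this set.

At a point of $W\cap\{h>H\}$, use reduced bases and the notation of \eqref{q}. The vector $1\in\Lambda_1$ has squared length $1/y_1$, and its image has squared length at least $c^2y_2$. Thus $c^2h\le\|v\|^2\le2S<H$, and $c=0$. It follows that $1\le|a|,|d|\le T$. In suitable orthonormal bases $v$ is now triangular with diagonal entries $a\sqrt{y_2/y_1}$ and $d\sqrt{y_1/y_2}$. So both ratios $y_1/y_2$ and $y_2/y_1$ are at most $2S$, and $y_i^2\ge H/2S>4$. In particular $h_i=y_i$ in a neighborhood of the point, where consequently $Q(v)=|P_v|^2/H$. At the point itself,
\[H\le|P_v|^2\le SH,\qquad\im P_v=dy_1-ay_2.\]

We compare $P_v$ with the rational function $r=j_1^{d}j_2^{-a}$ on $B$. By the Fourier expansion of $j$, the function $\log|j(\tau)|-2\pi\im\tau$ and its hyperbolic gradient are bounded for $\im\tau\ge2$. Hence $\log|r|-2\pi\im P_v$ and its gradient are $O(T)$, and we obtain
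\[\bigl|\log|r|\bigr|\ll\sqrt{SH},\qquad
|\nabla\sigma|^2=\frac{4|\nabla\im P_v|^2}{|P_v|^2}\ll\frac{\bigl|\nabla\log|r|\bigr|^2+T^2}{H}.\]
For any $Y>0$, pulling back the area of a cylinder gives
\[\int_{\{|\log|r||\le Y\}}\bigl|\nabla\log|r|\bigr|^2\,\omega=4\pi Y\deg r,\]
and $\deg r\ll T\vol(U)$ by \eqref{area}. There are at most $4T^2$ possible pairs $(a,d)$. Summing over them,
\[\int_{W\cap\{h>H\}}|\nabla\sigma|^2\,\omega\ll\left(T^3\sqrt{S/H}+T^2/H\right)\vol(U)\ll\vol(U).\qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{rare}}
Let $v$ be a lift, extended over a small disk. It is not Hodge, so $P_v$ has isolated zeros, away from which $\sigma_v$ is locally Lipschitz. By \eqref{q}, $\sigma_v$ is the supremum of the function $\log|P_v|^2-\log y_1y_2$ and of the functions $\log|P_v|^2-\log H$, taken over all choices of bases. Therefore $\sigma_v$ is subharmonic, and by \eqref{area} we have $\Delta\sigma_v\ge\omega$ where $h<H$.

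Choose a smooth nondecreasing function $\Phi:\R\to(-\infty,0]$ such that
\[\Phi'=1\text{ on }(-\infty,\log2T],\qquad\Phi=0\text{ on }[\log S,\infty),\qquad|\Phi''|\le2/L.\]
Define $\Theta=\sum_{\pm v}\Phi(\sigma_v)$ on $U$, the sum being over primitive lifts with $|\det v|\le T$, up to sign. Only admissible lifts contribute, and these have bounded norm, so the sum is locally finite. The chain rule gives
\[\Delta\Phi(\sigma_v)=\Phi'(\sigma_v)\,\Delta\sigma_v+\Phi''(\sigma_v)\,|\nabla\sigma_v|^2\,\omega.\]
(Near a zero of $P_v$ this holds because $\Phi$ is affine, and elsewhere by mollifying $\sigma_v$.) The first term on the right is nonnegative. At each point of the open set $G_T$ we have $h<H$, and there is a primitive lift with $\|v\|^2<T$. This lift has $|\det v|\le T$ and $Q(v)<2T$, so for it the first term is at least $\omega$ nearby. Using Lemma \ref{unique} for the second term, we find that on $U$
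\[\Delta\Theta\ge\psi\,\omega,\qquad\text{where }\psi=\mathbf 1_{G_T}-\frac2L\,\mathbf 1_W|\nabla\sigma|^2.\]
The measure $\psi\omega$ is finite by Lemma \ref{energy}.

Near a point of $B\smallsetminus U$, add to $\Theta$ the logarithmic potential of $|\psi|\omega$. Since $\Theta\le0$, the sum is subharmonic and bounded above on a punctured disk, so it extends subharmonically across the puncture. Thus $\Theta$ is integrable on $B$, and $\Delta\Theta$ is a measure on $B$ with nonnegative mass at each puncture. Its total mass is zero, so $\int_U\psi\,\omega\le0$. By Lemma \ref{energy},
\[\vol(G_T)\le\frac2L\int_W|\nabla\sigma|^2\,\omega\ll\frac{\vol(U)}{L}.\]
This proves Proposition \ref{rare}.\qed

\section{Proof of the Main Theorem}\label{proof}

The data in either theorem, together with a map of degree $n$ to $\P^1$, are defined over an algebraically closed subfield of $k$ which embeds in $\C$. Homomorphisms of elliptic curves over $U$ are unchanged by an extension of algebraically closed constant fields. We may therefore assume $k=\C$.

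\begin{proof}[Proof of Theorem \ref{main}]
The statement is symmetric in $\E_1$ and $\E_2$, by passing to the dual isogeny, so assume $\deg j_2\le\deg j_1$. By Lemma \ref{hodge} it is enough to find a Hodge lift of $\phi$. This is a local question on $U$, so we may pass to a connected \'etale cover of degree at most $6$ on which $\E_1[2]$ is constant. The new curve has a map to $\P^1$ of degree at most $6n$.

Put $T=(12n)^{C_0}$. For $p>T$, Proposition \ref{short} and Corollary \ref{small}(b) give $\vol(G_T)\gg\vol(U)$. If $\phi$ has no Hodge lift and $p>6(2Te^L)^5$, then Proposition \ref{rare} gives $\vol(G_T)\ll\vol(U)/L$. These bounds are incompatible when $L$ is a sufficiently large absolute constant. Fix such an $L$, and choose $C$ so that $(2n)^C\ge6(2Te^L)^5$ for all $n\geq 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geometric}]
Let $j_1,j_2$ be the two maps $B\to Z(p)\to X(1)$. Since $Z(p)$ is finite over $X(1)\times X(1)$, we may assume that $j_1$ is nonconstant. Choose an elliptic curve $\E_1$ with invariant $j_1$ over an open set $U\subset B$ on which $j_1\ne0,1728,\infty$.

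Suppose that $j_2$ is constant, possibly equal to $\infty$. Then $B$ maps to $\Gamma_y\backslash X(p)$, where $\Gamma_y\subset\PGL_2(\F_p)$ is the stabilizer of a point $y\in X(p)$ above $j_2$. The projective monodromy group of $\E_1[p]$ is therefore conjugate to a subgroup of $\Gamma_y$, which is cyclic. This contradicts Corollary \ref{small}(a), applied to the pair $(\E_1,\E_1)$ on a cover of degree at most $6$ trivializing $\E_1[2]$.

So $j_2$ is nonconstant, and after shrinking $U$ we may choose $\E_2$ in the same way. The pullback of $Z(p)\to X(1)\times X(1)$ to $U$ is the \'etale cover $\Isom(\E_1[p],\E_2[p])/\F_p^\times$, and our map gives a section of it. Monodromy multiplies a local representative $\phi$ of this section by scalars. These scalars are $\pm1$, because both monodromy representations have determinant $1$. After a quadratic twist of $\E_2$, then, $\phi$ is an isomorphism of local systems. By Theorem \ref{main} it is a multiple of the map induced by a cyclic isogeny, so $U$, and hence $B$, maps into a Hecke curve.
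\end{proof}

\begin{remark}
The converse of Theorem \ref{main} is well known. The gonality of $X_0(p)$ is $\gg p$ \cite{abramovich}, so after enlarging $C$ a non-isotrivial elliptic curve over $U$ has no cyclic isogeny of degree divisible by $p$. Isogenous curves then have isomorphic $p$-torsion, and the local system $\E[p]$ is a complete invariant of the isogeny class.
\end{remark}

\end{document}
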